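\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\A{\mathbb A}\def\Gm{\mathbb G_m}\def\PP{\mathbb P}\def\ZZ{\mathbb Z}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cB{\mathcal B}\def\cW{\mathcal W}\def\cO{\mathcal O}
\def\ch{\operatorname{ch}}\def\Spec{\operatorname{Spec}}\def\Lie{\operatorname{Lie}}
\def\un{\mathrm{un}}
\newcommand{\summary}[1]{{\small\noindent\textbf{Summary.} #1\par\medskip}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}

\begin{document}
\title[Weak factorization in positive characteristic]{Weak factorization in positive characteristic by weighted blow-ups of stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

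\begin{abstract}
Let $X_1$ and $X_2$ be birational smooth projective varieties over a perfect field of any characteristic. We prove that they are joined by a chain of weighted blow-ups and blow-downs of smooth proper algebraic stacks with finite diagonal, none of which touches the open set where $X_1$ and $X_2$ agree. The centres are weightings on smooth presentations; their supports may be parameterized inseparably, and the stabilizers need not be tame. The main step is the construction of a smooth birational cobordism. It rests on an invariant of singularities whose values are virtual characters.
\end{abstract}
\maketitle

\section{Introduction}

A birational map between smooth projective surfaces is a composite of blow-ups and blow-downs of points. The weak factorization problem asks for the same in every dimension, with smooth centres. In characteristic zero it was solved by W\l odarczyk \cite{W03} and by Abramovich, Karu, Matsuki and W\l odarczyk \cite{AKMW}, and the solution was extended to Deligne--Mumford stacks in \cite{Ha,BR}. In positive characteristic the general problem is open. Abramovich and Temkin \cite{AT} reduce it to a conjectural functorial resolution of singularities.

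The proofs in characteristic zero start from a birational cobordism \cite{W00}, a variety with an action of $\Gm$ whose first and last quotients are the two given varieties. The cobordism has to be made smooth, equivariantly and without disturbing its two ends. Alterations \cite{dJ} change the ends. Resolution in dimension three \cite{CP} reaches only the cobordisms of surfaces, and the recent work reported in \cite{PS} concerns large characteristic.

We solve the problem in every dimension and characteristic, at the price of working with algebraic stacks. Our main result, Theorem \ref{main}, is that a birational map between smooth projective varieties over a perfect field factors into weighted blow-ups and blow-downs of smooth proper stacks with finite diagonal, with centres outside the open set where the map is an isomorphism.

Weighted blow-ups of stacks were brought into resolution by Abramovich, Temkin and W\l odarczyk \cite{ATW} and by McQuillan \cite{McQ}; see also \cite{QR,W22}, and \cite{AQS} for plane curves in any characteristic. The authors of \cite{ATW} ask whether a still wider class of centres might give access to positive characteristic. The class we use is best seen on the Whitney umbrella $z^2+xy^2$ in characteristic $2$. Its weights are $\frac12$ for $z$ and $\frac13$ for $x$ and $y$. Blowing up with these weights achieves nothing, since the automorphisms
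\[(x,y,z)\longmapsto(x+u^2,\,y,\,z+uy)\]
carry the origin along the whole $x$-axis. We therefore adjoin $u$ as a variable and put the weights on $z+uy$, $x+u^2$ and $y$. We then divide by the translations of $u$, which act on the weighted normal cone once their parameter has weight $\frac16$. The whole $x$-axis of the cone becomes equivalent to the vertex, and is discarded with it. The stack so obtained has some stabilizers containing $\alpha_2$.

In general we lower the weights of the variables gradually, and adjoin a new variable whenever a symmetry of the current weight appears. The invariant records the weights of the variables minus the weights of the symmetries; for the umbrella it is $t^{1/2}+2t^{1/3}-t^{1/6}$. The symmetry groups are weighted relatives of the additive groups of Hironaka \cite{Hi} and Giraud \cite{Gi}.

Factorization by blow-ups of \emph{schemes} along smooth centres is not proved here. Our stacks need not be tame, so the destackification of \cite{BR} does not apply to them. We also make no claim about normal crossings.

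The paper is arranged as follows. Section \ref{prelim} fixes conventions, and Section \ref{blow} defines centres and their blow-ups. Section \ref{cones} studies the symmetries of weighted cones. In Section \ref{models} we attach to a germ of ideal a saturated model, prove that it is essentially unique, and show that the resulting invariants are well ordered. Section \ref{spec} is about semicontinuity. In Section \ref{res} we show that the invariant drops when its maximal locus is blown up, which gives the embedded resolution we need. Section \ref{mainsec} contains the main theorem. There we build and resolve the cobordism, and cross its walls as in \cite{Th,W00}, using Drinfeld's interpolation \cite{Dr} on equivariant charts.

\section{Preliminaries}\label{prelim}
\summary{We fix conventions, and recall graded spaces and weightings.}

\subsection{Conventions}
Let $k$ be a perfect field and $K$ an algebraic closure. A \emph{stack} is an algebraic stack of finite type over $k$ with affine diagonal. A \emph{test ring} is the valuation ring $O\supset k$ of an algebraically closed field, complete for a nontrivial non-archimedean absolute value. We write $V$ for the test ring of the completed algebraic closure $\Omega$ of $K(\!(\varpi)\!)$; its residue field is $K$. Sections \ref{cones} and \ref{models}, and Proposition \ref{alg}, hold with any algebraically closed field in place of $K$.

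\subsection{Graded spaces}
A \emph{graded space} is an affine space $X$ whose coordinates carry positive rational weights $a_i$. Its \emph{character} is $\ch X=\sum t^{a_i}$. For $w>0$, let $X^{\ge w}$ be the subspace on which all homogeneous functions with weight in $(0,w)$ vanish, and define $X^{>w}$ similarly. Graded maps respect these subspaces. Over a field we use the following facts freely.
\begin{enumerate}
\item A graded map is finite if and only if the preimage of the origin is a single point.
\item A graded map is an isomorphism if its linear part is invertible. It is also an isomorphism if it is finite and its source and target have the same character, as one sees by comparing Hilbert series.
\item A smooth variety whose coordinate ring is generated in positive weights is a graded space.
\item In a family of graded closed subschemes of a graded space, the dimension of the fibre is upper semicontinuous.
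\end{enumerate}

\subsection{Weightings}
We follow \cite{LM,QR}. A \emph{weighting} on a smooth affine scheme $Y$ is a sequence of ideals $F_n$, $n\in\ZZ$, with the following properties. They are trivial for $n\le0$, and all are trivial outside the \emph{support} $S$ cut out by $F_1$. \'Etale locally along $S$ there are functions $z_i$, forming part of a coordinate system and carrying positive integer weights, such that $F_n$ is generated by the monomials in the $z_i$ of weight at least $n$.

The \emph{degeneration} $B(Y)=\Spec\bigoplus_nF_ns^{-n}$ is smooth over $\A^1=\Spec k[s]$, equals $Y\times\Gm$ where $s\ne0$, and carries an action of $\Gm$. Its \emph{vertex} $S\times\A^1$ is cut out by the $F_ns^{-n}$ with $n>0$. For a test ring $O$ and $y\in Y(O)$ put
\[\rho(y)=\max\{|g(y)|^{1/n}:\ n>0,\ g\in F_n\}.\]
The maximum may be taken over finitely many generators. The $O$-points of $B(Y)$ with $s\neq0$ are the pairs $(y,s)$ with $\rho(y)\le|s|$. Such a point reduces into the vertex exactly when $\rho(y)<|s|$.

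\section{Weighted blow-ups of stacks}\label{blow}
\summary{A centre is a weighting on a presentation along which the presenting groupoid degenerates smoothly. We show that its blow-up is smooth and proper.}

\subsection{Centres}
Let $\cX$ be a smooth stack and $Y\to\cX$ a smooth surjection from an affine scheme with a weighting. Put $B=B(Y)$ and $Q=B\times_{\cX\times\A^1}B$. Let $R$ be the normalization of the closure in $Q$ of the open set $\{s\ne0\}$. It is finite over $Q$, and equal to $Q$ where $s\neq 0$. Hence:
\begin{quote}
$(*)$ a morphism to $Q$ from a normal integral scheme on which $s$ is not identically zero lifts uniquely to $R$.
\end{quote}

\begin{defn}\label{centre}
The weighting is a \emph{centre} on $\cX$ if:
\begin{itemize}
\item[(C1)] the projections $R\to B$ are smooth;
\item[(C2)] the image $\Sigma$ of $S$ in $\cX$ is closed, and for every test ring $O$, every $O$-point of $\cX$ with image in $\Sigma$ lifts to $S$.
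\end{itemize}
We call $\Sigma$ the \emph{support} of the centre.
\end{defn}

Under (C1), property $(*)$ makes $R\rightrightarrows B$ a smooth groupoid, on which $\Gm$ acts. Let $B^{\un}$ be the set of points which are $R$-equivalent to a point of the vertex.

\begin{lem}\label{minlift}
Assume \textup{(C1)}. Let $O$ be a test ring and $x\in\cX(O)$.
\begin{enumerate}
\item A point $(y,s)\in B(O)$ above $x$, with $s\ne0$, reduces into $B^{\un}$ if and only if $x$ has a lift $y'\in Y(O)$ with $\rho(y')<|s|$.
\item If $x$ has no lift to $S$, then $\rho$ attains a positive minimum on the lifts of $x$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $y'$ exists, then $(y',s)$ reduces into the vertex, and by $(*)$ it is joined to $(y,s)$ by an arrow in $R(O)$. Conversely, an arrow from the reduction of $(y,s)$ to the vertex lifts to $R(O)$ by Hensel's lemma, and its target is the required $(y',s)$.

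(2) The lifts of $x$ are the points of a nonempty affinoid space. On it, a power of $\rho$ has the form $\max|g_i|$, for finitely many functions without common zero. Apply the maximum modulus principle \cite[6.2.1]{BGR} to $1/g_i$ on the rational domain where $|g_i|$ is largest.
\end{proof}

\subsection{The blow-up}
For a centre, $B^{\un}$ is closed. Indeed, by (C1) it lies in the closure of its part $s\ne0$. An $O$-point $(y,s)$ whose generic point lies in that part maps into $\Sigma$, so it reduces into $B^{\un}$ by (C2) and Lemma \ref{minlift}.

\begin{defn}
The \emph{weighted blow-up} of $\cX$ along the centre is the quotient $\cX'$ of $B^\circ=B\smallsetminus B^{\un}$ by the smooth groupoid $R\times\Gm$. Its \emph{exceptional divisor} $E$ is defined by $s=0$.
\end{defn}

If the weighting is pulled back from $\cX$, this is the weighted blow-up of \cite{ATW,QR}. Centres and their blow-ups restrict to open substacks, after $Y$ is replaced by an affine cover of the preimage.

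\begin{prop}\label{proper}
The stacks $\cX'$ and $E$ are smooth. The morphism $\cX'\to\cX$ is proper with finite diagonal. It is an isomorphism over $\cX\smallsetminus\Sigma$, whose preimage is $\cX'\smallsetminus E$.
\end{prop}
\begin{proof}
Only the second sentence needs proof. The diagonal is presented by the affine morphism $(R\times\Gm)|_{B^\circ}\to B^\circ\times_\cX B^\circ$. To see that it is proper, it suffices to test points $(y,s),(y',s')\in B^\circ(O)$ above the same $x$, with $s,s'\ne0$, since this condition defines a dense open set. By Lemma \ref{minlift}, both $|s|$ and $|s'|$ equal the minimum of $\rho$ on the lifts of $x$. So $s'/s\in\Gm(O)$, and $(*)$ gives the arrow.

The morphism being separated, it is proper if the existence part of the valuative criterion holds for points whose generic point is in the dense open set $\cX'\smallsetminus E$ \cite[More on Morphisms of Stacks]{St}. For such an $x\in\cX(O)$, choose a lift $y$ minimizing $\rho$, and $s$ with $|s|=\rho(y)$. Then $(y,s)\in B^\circ(O)$.
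\end{proof}

\section{Cones and their symmetries}\label{cones}
\summary{We compare all the symmetries of a weighted cone with those coming from a given family. In \ref{counting} we bound the number of variables of the lightest weight.}

\subsection{Saturation}
For a graded space $X$ over $K$, let $U(X)$ be the group of automorphisms
\[x_i\longmapsto x_i+(\text{a combination of monomials of weight}<a_i).\]
It is a graded space, the coefficient of $x^\alpha$ in the $i$-th component having weight $a_i-\operatorname{wt}x^\alpha$. The group law is graded.

\begin{defn}
A \emph{cone} $C=(X,c,H,\psi)$ consists of graded spaces $X$ and $H$, a tuple $c$ of functions of weight $1$ on $X$, and a graded map $\psi:X\times H\to X$ such that $\psi(x,0)=x$, $c(\psi(x,h))=c(x)$, and $\psi(0,\cdot):H\to X$ is finite. It is \emph{minimal} if $\psi(0,\cdot)$ has zero linear part.
\end{defn}

Restriction to $X^{\ge w}$ and $H^{\ge w}$ gives a cone $C^{\ge w}$; likewise $C^{>w}$. Let $A\subset U(X)$ be the reduced subgroup fixing $c$, and $A_0\subset A$ the reduced stabilizer of the origin. Both are graded spaces. Let $\nu_j$ be the weights of $H$. Let $N$ be the graded space of polynomial maps $n:X\to H$ whose $j$-th component involves only monomials of weight $<\nu_j$, and let $N_0$ be defined by $n(0)=0$. There is a graded map
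\[\theta:N\to A,\qquad\theta(n)(x)=\psi(x,n(x)),\]
and $\theta(N_0)\subset A_0$.

\begin{lem}\label{theta}
The map $\theta$ is finite.
\end{lem}
\begin{proof}
The map $(x,h)\mapsto(x,\psi(x,h))$ is finite. If $\theta(n)=1$, the same holds along the orbit of $n$ under the scaling action. So the value at any given $x$ is constant along this orbit, and it is zero in the limit. Thus $n=0$.
\end{proof}

\begin{defn}
Put $\delta(C)=\ch A-\ch N$. The cone is \emph{$w^+$-saturated} if $\ch A_0=\ch N_0$ and $\delta(C)$ has no exponent $>w$. The coefficient $e_w(C)$ of $t^w$ in $\delta(C)$ is then its \emph{excess}. The cone is \emph{$w$-saturated} if moreover $e_w(C)=0$.
\end{defn}

\begin{rem}\label{open}
(1) By Lemma \ref{theta}, $\dim N^{\ge\mu}\le\dim A^{\ge\mu}$ and $\dim N_0^{\ge\mu}\le\dim A_0^{\ge\mu}$ for all $\mu$. Saturation says that certain of these inequalities are equalities. The left sides depend only on the weights. So in a family of cones both kinds of saturation are open conditions, and the excess is nonnegative and upper semicontinuous.

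(2) If $C$ is $w^+$-saturated then $\theta:N_0\to A_0$ is an isomorphism. If $C$ is $w$-saturated, so is $\theta:N^{\ge w}\to A^{\ge w}$.

(3) Suppose that $C$ is minimal and $w$-saturated, and that $X=X^{\ge w}$. Then every vector field in $\Lie A$ vanishes at the origin. Indeed, only its components of weight $\ge w$ can contribute, and these come from $N$.
\end{rem}

\begin{lem}\label{idle}
Let $C,C'$ be cones with $X'=X\times\A^1$ and $c'=c$, the new variable having weight $a$. Assume one of the following:
\begin{enumerate}
\item $\ch H'=\ch H+t^a$;
\item $\ch H'=\ch H$ and $X=X^{\ge a}$.
\end{enumerate}
Then $C$ is $a^+$-saturated if and only if $C'$ is. When they are, $\delta(C')=\delta(C)$ in case \textup{(1)}, and $\delta(C')=\delta(C)+t^a$ in case \textup{(2)}.
\end{lem}
\begin{proof}
Let $T$ be the linear operator sending $t^\mu$ to the sum of the $t^{\mu-ma}$ with $m\ge0$ and $\mu-ma>0$. Let $q=\sum t^{a-\operatorname{wt}x^\alpha}$, summed over the monomials on $X$ of weight $<a$. An element of $A'$ consists of a polynomial map $\A^1\to A$, whose component of weight $\mu$ has degree $<\mu/a$, and of an arbitrary shift of the new variable by monomials of weight $<a$. Hence
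\[\ch A'=T\ch A+q,\qquad\ch A_0'=\ch A_0+(T-1)\ch A+q-t^a.\]
In case (1) the same formulas hold for $N$. In case (2) we have $q=t^a$, and they hold for $N$ with the term $q$ omitted from the first. Finally, $T$ preserves the largest exponent, and fixes every character with no exponent $>a$.
\end{proof}

\begin{lem}\label{light}
Let $C$ be a cone with $X=X^{\ge w}$ and $H=H^{>w}$. If $C^{>w}$ is $w^+$-saturated, so is $C$.
\end{lem}
\begin{proof}
Let $y$ be the variables of weight $w$ and $z$ the others. The map $\psi$ fixes $y$. Substituting $\lambda y$ for $y$ in $c$ and in the $z$-components of $\psi$ gives a family of cones. It is isomorphic to $C$ for $\lambda\ne0$, and is $w^+$-saturated for $\lambda=0$ by Lemma \ref{idle}. Apply Remark \ref{open}.
\end{proof}

\subsection{Counting variables}\label{counting}
Let $\gamma(C)$ be the codimension of the orbit $A\cdot0$ in $X$. Since the orbit contains $\psi(0,H)$, we have $\gamma(C)\le\dim X-\dim H$.

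\begin{lem}\label{count}
Let $C$ be a minimal $w$-saturated cone, where $w$ is the least weight of $X$ and all weights are at most $1$. Then:
\begin{enumerate}
\item $\gamma(C^{>w})\le\gamma(C)$;
\item $\dim X$ is bounded in terms of $\dim X^{>w}$, $\gamma(C)$ and $w$;
\item if $\gamma(C^{>w})=\gamma(C)$, then $w$ lies in the group generated by the weights of $X^{>w}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y$ be the variables of weight $w$ and $z$ the others. The group $A$ acts on $y$ by translations, which form a linear subspace $L$. Write $y=(y',y'')$ with $L=\{y'=0\}$. Let $A_1$ be the reduced kernel of $A\to L$. It acts on $X^{>w}$ by symmetries of $C^{>w}$. Therefore $\gamma(C)\ge\gamma(C^{>w})+\#y'$, which gives (1).

Let $\mathfrak a$, $\mathfrak a_1$ and $\mathfrak u$ be the Lie algebras of $A$, of $A_1$ and of the group $U$ in the variables $(z,y')$. By Remark \ref{open} (3), no $\zeta\in\mathfrak a$ has a $y$-component. So $\zeta$ is a polynomial map $L\to\mathfrak u$. For $l\in L$, let $\mathfrak a_1(l)\subset\mathfrak u$ be the space of values at $l$ of elements of $\mathfrak a_1$. We claim that the graded map
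\[\mathfrak a/\mathfrak a_1\longrightarrow\mathfrak u/\mathfrak a_1(0),\qquad\zeta\longmapsto\zeta(0),\]
is injective.

Let $\zeta$ be homogeneous with $\zeta(0)\in\mathfrak a_1(0)$. The smooth group $A/A_1$ is commutative, since its points embed in $L$. Thus $\operatorname{Ad}(g)\zeta\in\zeta+\mathfrak a_1$ for all $g\in A$. Since $A$ normalizes $A_1$ and is transitive on $L$, it follows that $\zeta(l)\in\mathfrak a_1(l)$ for all $l$, and that $\dim\mathfrak a_1(l)$ is constant. Hence $\zeta=\sum\varphi_j(y'')\zeta_j$, with homogeneous polynomials $\varphi_j$ and homogeneous $\zeta_j\in\mathfrak a_1$. Choose a graded curve $g_j:\A^1\to A_1$ with tangent $\zeta_j$. The automorphisms $x\mapsto g_j(\lambda\varphi_j(y''))\,x$ form a curve in $A_1$, parameterized by $\lambda$, with tangent $\varphi_j\zeta_j$. So $\zeta\in\mathfrak a_1$, proving the claim.

We get $\#y''\le\dim\mathfrak u$, whence (2). Under the hypothesis of (3) there is no $y'$, so the weights of $A/A_1$ lie in the group generated by those of $z$. A component of $A/A_1\to L$ is a nonzero function of weight $w$, which gives (3).
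\end{proof}

\section{Saturated models}\label{models}
\summary{We attach to an ideal in a power series ring a weighted formal chart in which all symmetries of the cone come from the fibres of the chart. Existence is proved in \ref{ssex} and uniqueness in \ref{ssun}. The resulting invariants are shown to be well ordered in \ref{sswo}.}

\subsection{Models}
A \emph{disc} is the formal spectrum of a power series ring over $K$ or $V$. Maps of discs preserve the origins. When the variables carry weights, a series has weight $\ge a$ if all its monomials do. A map is \emph{filtered} if it pulls back each variable of weight $a$ to a series of weight $\ge a$. Its \emph{leading part} is obtained by keeping the terms of weight $a$ and setting the variables of weight zero equal to $0$.

Let $Z$ be a disc and $f$ a finite tuple of functions vanishing at the origin.

\begin{defn}
A \emph{model} of $f$ consists of a disc $Y$ with variables of rational weights $a_i\in[0,1]$, a disc $\widehat H$ with variables $h_j$ of rational weights $\nu_j\in(0,1]$, and maps $\pi:Y\to Z$ and $\Phi:Y\times\widehat H\to Y$, such that:
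\begin{enumerate}
\item $d\pi$ is surjective, $\Phi(y,0)=y$, $\pi\Phi(y,h)=\pi(y)$, and the differential of $\Phi(0,\cdot)$ is an isomorphism onto $\ker d\pi$;
\item $f\circ\pi$ has weight $\ge1$, and $\Phi$ is filtered;
\item the part $c$ of weight $1$ of $f\circ\pi$ and the leading part $\psi$ of $\Phi$, in the variables of positive weight, form a cone $C=(X,c,H,\psi)$.
\end{enumerate}
Over $V$, condition (3) is imposed on the closed fibre, and follows on the generic one. We call the $h_j$ \emph{parameters}, and put $\chi(Y)=\ch X-\ch H$. A model over a field is \emph{minimal} if $C$ is, and \emph{saturated} if $C^{\ge w}$ is $w$-saturated for every $w>0$.
\end{defn}

Given (1) and (2), condition (3) only asks that $\psi(0,\cdot)$ be finite.

For rational $w\in(0,1]$, the \emph{truncation} $Y(w)$ is obtained by raising to $w$ all weights below $w$, of variables and of parameters. It is again a model. Indeed, the derivatives of $\Phi(0,\cdot)$ with respect to the raised parameters have components only along raised variables, and are independent by (1); this gives the finiteness. In $Y(w)$, the tuple $c$ and the unraised components of $\psi$ are those of $C^{\ge w}$.

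\begin{lem}\label{reduce}
For every model $Y$ over $K$ there is a minimal model $Y_0$ with $\chi(Y_0)=\chi(Y)$, and with filtered maps $Y_0\rightleftarrows Y$ over $Z$. For each $w$, the cone $C^{\ge w}$ is $w$-saturated for $Y$ if and only if it is so for $Y_0$.
\end{lem}
\begin{proof}
If $Y$ is not minimal, then $\partial(y_1\circ\Phi)/\partial h_1$ is a unit for some variable $y_1$ and parameter $h_1$ of the same weight $a$. Solve $y_1\circ\Phi(y,h_1,h')=0$ as $h_1=\eta(y,h')$. The series $\eta$ is a multiple of $y_1\circ\Phi(y,0,h')$, so it has weight $\ge a$. Then $Y_0=\{y_1=0\}$, with the map $\Phi(y,\eta(y,h'),h')$, is a model, and $y\mapsto\Phi(y,\eta(y,0),0)$ is a filtered retraction onto it. The graded isomorphism $(x,h_1)\mapsto\psi(x,h_1,0)$ identifies $X$ with $X_0\times\A^1$, compatibly with $c$. So Lemma \ref{idle} (1) applies for $w\le a$, and nothing changes for $w>a$. Repeat until the model is minimal.
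\end{proof}

\begin{lem}\label{straight}
Let $Y$ be a model over $K$ or $V$ with all weights $\ge w$. Write its variables as $(z,u)$ and its parameters as $(h,l)$, where $u$ and $l$ have weight $w$. Assume that $c$ depends only on $z$, and that $c$ and $\psi_z(z,0,h,0)$ form a $w$-saturated cone $C_z$ on the closed fibre.

Then a homogeneous substitution for $h$, congruent to $h$ modulo $(u,l)$, makes $\psi_z$ independent of $u$ and $l$. Over $V$, the substitution is trivial on the closed fibre if $\psi_z$ already has this property there.
\end{lem}
\begin{proof}
Let $N$ and $\theta$ refer to $C_z$. By Remark \ref{open}, $\theta$ embeds $N^{\ge w}$ as a closed subscheme $G$ of the group $U$, and $G=A^{\ge w}$ on each fibre. For $n\in N^{\ge w}$, put
\[\theta_{u,l}(n)=\bigl(z\mapsto\psi_z(z,u,n(z),l)\bigr).\]
This is a graded map to $G$, since its source is a graded space with weights $\ge w$ and its values preserve $c$. The map $(n,u,l)\mapsto(\theta_{u,l}(n),u,l)$ has invertible linear part, so it is an isomorphism. Regard $h$ as a constant element of $N^{\ge w}$, and define $n(h,u,l)$ by $\theta_{u,l}(n)=\theta(h)$. It equals $h$ when $u=l=0$, and vanishes when $h=l=0$. Substitute $n(h,u,l)(z)$ for $h$.
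\end{proof}

\begin{rem}\label{lower}
Call a positive number \emph{critical} if it has the form $(b-\lambda)/m$, where $b$ is $1$ or a weight of $z$, where $\lambda$ is a sum of weights of $z$ and $h$, and where $m\ge1$ is an integer. Critical numbers accumulate only at $0$. After Lemma \ref{straight}, the common weight of $u$ and $l$ can be lowered as far as the largest critical number below $w$, and $Y$ remains a model. Condition (2) is checked monomial by monomial, and (3) holds as for truncations.

If $1$ and the weights of $z$ and $h$ lie in $\frac1D\ZZ$, the substitution is trivial up to order $1/(Dw)$ in $(u,l)$, by homogeneity. So such substitutions converge when they are performed for a sequence of weights tending to $0$.
\end{rem}

\begin{lem}\label{zero}
Let $Y$ be a model over $K$ with variables $(z,u)$, where $u$ has a weight $w>0$ smaller than all other weights. Assume that $C^{>w}$ is $\mu$-saturated for all $\mu>0$, and that $f\circ\pi$ still has weight $\ge1$ when $u$ is given weight $0$. Then, after a change of $\Phi$, giving $u$ weight $0$ yields a model with cone $C^{>w}$.
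\end{lem}
\begin{proof}
Apply Lemma \ref{straight} at $w$ and at each smaller critical number, and pass to the limit.
\end{proof}

\subsection{Existence}\label{ssex}
A \emph{stage of level $w$} is a model with all weights $\ge w$, such that $C$ is $w^+$-saturated and $C^{\ge\mu}$ is $\mu$-saturated for every $\mu>w$. For instance $Z$ itself, with all weights $1$ and no parameters, is a stage of level $1$.

\begin{prop}\label{exist}
Let $Y$ be a stage of level $w$ over $K$, with excess $e=e_w(C)$. There is a saturated model whose character agrees with $\chi(Y)-et^w$ in all exponents $\ge w$.
\end{prop}
\begin{proof}\leavevmode

\step{1}{Adjoining the missing symmetries.}
Let $G=A^{\ge w}$. The functions of weight $w$ define a homomorphism $\epsilon$ from $G$ onto a vector group, with kernel $A^{>w}$. On $N^{\ge w}$, the map $\epsilon\theta$ is linear in the coordinates of weight $w$. It is injective on these, because $\theta$ is finite and $\dim N^{>w}=\dim A^{>w}$. Choose a complement $P$ to its image; then $\dim P=e$. Choose a graded map $\sigma:P\to G$ with $\epsilon\sigma(u)=u$.

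Adjoin variables $u\in P$ and parameters $v\in P$, of weight $w$, and set
\[\pi'(y,u)=\pi(\sigma(u)y),\qquad
\Phi'(y,u,h,v)=\bigl(\sigma(u+v)^{-1}\Phi(\sigma(u)y,h),\ u+v\bigr).\]
The leading part of $f\circ\pi'$ is $c(y)$. At $u=0$, the leading part of the first component of $\Phi'$ is $\psi'(y,h,v)=\sigma(v)^{-1}\psi(y,h)$.

Suppose $\psi'(0,h,v)=0$. Then $\sigma(v)^{-1}\theta(h)$ lies in $A_0^{\ge w}=\theta(N_0^{\ge w})$. Applying $\epsilon$ gives $v=0$, and then $h=0$. So we have a model, and $(X,c,H\times P,\psi')$ is a cone. Its space $N$ has gained $e$ coordinates of weight $w$, and $N_0$ is unchanged. Hence this cone is $w$-saturated.

\step{2}{Passing to the next level.}
Apply Lemma \ref{straight}, with $y$ in the role of $z$, all parameters in the role of $h$, and no $l$. Lower the weight of $u$ slightly, and apply Lemma \ref{reduce}. This removes only variables among $y$, and does not depend on the exact weight of $u$. Call the remaining ones $z$, and their cone $C_z$; it is minimal and $w$-saturated.

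Now lower the weight of $u$ to the largest number $w'<w$ which is critical for the remaining weights, or is an exponent of $\delta(C_z)$. By Lemma \ref{light} the result is a stage of level $w'$. Its character is $\chi(Y)-et^w$ in exponents $\ge w$. Iterating, we get stages of levels $w=w_0>w_1>\cdots$.

\step{3}{The limit.}
Throughout, $\gamma(C_z)\le\#z-\#h\le\dim Z$. By Lemma \ref{count}, the group generated by the weights of $z$ grows only finitely often. New variables $z$ have strictly decreasing positive weights in this group, so they appear only finitely often. As $\#h\le\#z$, the same is true of new parameters. From some point on, therefore, $C_z$ is constant. Then $w_j\to0$, and $C_z$ is $\mu$-saturated for all $\mu>0$.

At each of these late steps, $P$ maps isomorphically onto the translations of the old variables $u$, which Lemma \ref{reduce} then removes. Identifying $P$ with the $u$-space, we find
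\[\pi_{j+1}=\pi_j\circ\tau_j,\qquad\tau_j(z,u)=\sigma_j(u)(z,0).\]
The map $\tau_j$ fixes $u$, and is the identity up to an order in $u$ which tends to infinity, as in Remark \ref{lower}. So for large $j$ the product $\tau=\tau_j\tau_{j+1}\cdots$ converges, and $f\circ\pi_j\circ\tau$ has weight $\ge1$ when $u$ has weight $0$. If $u$ is given a weight strictly between $w_j$ and $w_{j-1}$, then $\tau$ is filtered and its leading part is the identity. Transport $\Phi$ by $\tau$ and apply Lemma \ref{zero}.
\end{proof}

\subsection{Uniqueness}\label{ssun}
\begin{prop}\label{unique}
Let $Y_1,Y_2$ be saturated models of $f$ over $K$. Then $\chi(Y_1)=\chi(Y_2)$, and there are filtered maps $Y_1\rightleftarrows Y_2$ over $Z$.
\end{prop}
\begin{proof}
We may assume that both are minimal. Any map over $Z$ is filtered from $Y_1(1)$ to $Y_2(1)$. Suppose we have filtered maps $\varphi:Y_1(w)\to Y_2(w)$ and $\varphi':Y_2(w)\to Y_1(w)$ over $Z$. Let $z_i$ denote the variables of $Y_i$ of weight $\ge w$, and $u_i$ the others. Let $g(z_1,u_1)$ be the leading part of $z_2\circ\varphi$, and put $\lambda=g(\cdot,0)$. Then $c_2(g(z_1,u_1))=c_1(z_1)$, where $c_i$ belongs to $C_i^{\ge w}$.

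We claim that every graded endomorphism of $X_i^{\ge w}$ preserving $c_i$ is invertible. The non-invertible ones form a linear algebraic semigroup. If it is nonempty it contains an idempotent \cite[Ch.~3]{Pu}, which in suitable homogeneous coordinates is a coordinate projection. Then $c_i$ is independent of some variable, contrary to Remark \ref{open} (3). This proves the claim. Applying it to the two composites of $\lambda$ with its analogue for $\varphi'$, we see that $\lambda$ is an isomorphism.

Thus $g(z_1,u_1)=a(u_1)\lambda(z_1)$, where $a$ is a graded map into the group $A^{\ge w}$ of $C_2^{\ge w}$. Write $a(u_1)^{-1}=\theta(n(u_1))$, and replace $\varphi$ by
\[\Phi_2\bigl(\varphi,\ n(u_1)(z_2\circ\varphi)\bigr),\]
the parameters of weight $<w$ being set to zero. This map is still over $Z$, and now $g=\lambda(z_1)$. So it stays filtered down to the next number which is a weight of one of the models or is critical for these weights. Do the same for $\varphi'$, and continue. As in Remark \ref{lower} the corrections converge, to filtered maps $Y_1\rightleftarrows Y_2$.

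For small $w$, the map $\lambda$ shows that $\ch X_1=\ch X_2$ and $\ch A_1=\ch A_2$. By saturation $\ch N_1=\ch N_2$, and $\ch N$ determines $\ch H$ once $\ch X$ is known.
\end{proof}

\begin{defn}
Let $I$ be an ideal on a smooth $K$-scheme $Z$, and $\xi$ a closed point at which $I$ vanishes. The \emph{invariant} $\iota(I,\xi)$ is the character of a saturated model of a system of generators of $I$ on the completion of $Z$ at $\xi$. At other closed points we put $\iota=-\infty$. We write $\chi\prec\chi'$ if the term of $\chi-\chi'$ with the largest exponent has a positive coefficient, and we let $-\infty$ be the least element.
\end{defn}

The span of $c$ does not depend on the generators, so neither does $\iota$. Saturated models remain saturated under extension of the algebraically closed base field, and when variables of weight $0$ are added to both $Y$ and $Z$. Hence $\iota$ is defined at every point of a smooth stack, through geometric points of charts, and is compatible with smooth morphisms. By Proposition \ref{exist} at level $1$, the coefficient of $t$ in $\iota(I,\xi)$ is the rank of the differentials of the elements of $I$ at $\xi$.

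\subsection{Well-ordering}\label{sswo}
\begin{prop}\label{wo}
For each $n$, the characters of saturated models with $\dim X-\dim H\le n$ form a well-ordered set.
\end{prop}
\begin{proof}
Consider a minimal such model. We first make two observations.

(a) Each weight $w$ of $X$ has the form $(1-\lambda)/m$, with $\lambda$ a sum of larger weights of $X$. Indeed, by Remark \ref{open} (3), the tuple $c$ of $C^{\ge w}$ involves the variables of weight $w$.

(b) Each weight $w$ of $H$ lies in the group generated by the weights of $X^{>w}$. Indeed, by minimality $(X^{>w},c,H^{\ge w},\psi)$ is a cone. As $C^{>w}$ is $w^+$-saturated, Lemma \ref{theta} forces the group $A$ of this cone to have the weight $w$. So $w$ is a weight of $U(X^{>w})$.

By Lemma \ref{count}, $\gamma(C^{\ge w})\le n$ for all $w$, and the group generated by the weights of $X^{\ge w}$ grows at most $n$ times as $w$ decreases. Together with (a), (b), Lemma \ref{count} (2) and the inequality $\dim H^{\ge w}\le\dim X^{\ge w}$, this leaves finitely many possibilities for the pair $(\ch X^{\ge w},\ch H^{\ge w})$, for each fixed $w>0$.

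Suppose that $\chi_1\succ\chi_2\succ\cdots$. Passing to a subsequence, we may assume that for every $w$ this pair is eventually constant. The limiting weights lie in some $\frac1D\ZZ$, so they define a character $\chi$ with finitely many terms. We may assume $\chi_j\ne\chi$ for all $j$. For large $j$, let $w_j$ be the largest weight of $X_j$ below $1/D$; it exists by (b), and $w_j\to0$. By (b) again, the leading term of $\chi_j-\chi$ is a positive multiple of $t^{w_j}$. Then $\chi_j\prec\chi_{j'}$ for $j'\gg j$, a contradiction.
\end{proof}

\section{Specializations}\label{spec}
\summary{Saturated models can be chosen algebraic, and they lift along a specialization unless the invariant changes. It follows that the invariant is upper semicontinuous.}

\subsection{Algebraic models}
Let $I=(f)$ be an ideal on a smooth affine $K$-scheme $Z$, vanishing at a closed point $\xi$.

\begin{prop}\label{alg}
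There exist a smooth morphism $\pi:Y\to Z$ with $Y$ affine, functions $z_i$ cutting out transversally a subscheme $S\subset Y$ with a point $y_0$ above $\xi$, an \'etale morphism $Y^\sharp\to Y\times\A^M$ which is an isomorphism over $Y\times\{0\}$, a $Z$-morphism $\Phi:Y^\sharp\to Y$, and positive weights for the $z_i$ and for the coordinates $h_j$ of $\A^M$, such that:
\begin{enumerate}
\item the induced map $Y^\sharp\to Y\times_ZY$ is \'etale;
\item the completion at every closed point of $S$ is a saturated model, the coordinates along $S$ having weight $0$.
\end{enumerate}
In particular $\iota$ is constant on $\pi(S)$.
\end{prop}
We call these data an \emph{algebraic model} at $\xi$.
\begin{proof}
Take a saturated model, with variables $z$ of positive weight and $u$ of weight $0$. Identify its disc, over $Z$, with a completion of $Z\times\A^M$. That $f$ has weight $\ge1$ is expressed by finitely many equations $f=\sum g_\alpha z^\alpha$. By Artin approximation \cite{Ar}, there are algebraic coordinates with the same property, agreeing with $(z,u)$ to any given order. For a fixed small $w$ and a high enough order, both systems give the same filtration and the same leading parts in $Y(w)$. By Lemma \ref{zero} the algebraic coordinates carry a model with the same cone.

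The conditions on $\Phi$ are now polynomial equations, so $\Phi$ too can be approximated by an algebraic map with the same leading and linear parts. Spread these data out to an \'etale neighbourhood of the origin. The cones at the points of $S$ form a family, and (2) holds near $y_0$ by Remark \ref{open}.
\end{proof}

\subsection{Lifting models}
\begin{prop}\label{lift}
Let $f$ be a tuple in $V[\![x]\!]$ whose reduction vanishes at the origin. Let $\iota_0$ and $\iota_\Omega$ be its invariants at the origin over $K$ and over $\Omega$. Then $\iota_\Omega\preceq\iota_0$. If equality holds, and $Y$ is a saturated model of the reduction of $f$, then for arbitrarily small $w>0$ the truncation $Y(w)$ lifts to a model of $f$ over $V$.
\end{prop}
\begin{proof}
We may assume $f(0)=0$. Then $Y(1)$ lifts: write $Y$ as a product of $Z$ with a disc, and lift the second component of $\Phi$. Suppose that $Y(w)$ has been lifted. Let $u$ and $l$ be the variables and parameters of $Y$ of weight $<w$, and $z$ and $h$ the others. By Lemma \ref{idle}, the closed fibre is a stage of level $w$ with excess $e=\#u-\#l$. Its character is $\iota_0+et^w$ in exponents $\ge w$. By Remark \ref{open}, the generic fibre is a stage of level $w$ with excess $e'\le e$. By Proposition \ref{exist},
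\[\iota_\Omega=\iota_0+(e-e')t^w\quad\text{in exponents}\ge w.\]
If $e'<e$ then $\iota_\Omega\prec\iota_0$, and we are done.

Assume $e'=e$. Then the groups $A^{\ge w}$ of the two fibres have the same character. Let $G$ be the flat closure of the generic one. Its closed fibre has the same Hilbert series. It is supported inside the special group, and hence on all of it, by dimension. So it equals the special group, and $G$ is a graded space over $V$.

The translations of $u$ lie in the closed fibre of $G$. Lift them to a graded map $\sigma$ from the $u$-space to $G$. The graded automorphism $(z,u)\mapsto\sigma(u)(z,0)$ is the identity on the closed fibre. After this change of coordinates, $c$ depends only on $z$. By Lemma \ref{straight} and Remark \ref{lower} we obtain a lift of $Y(w')$, where $w'$ is the largest number below $w$ which is critical or is a weight of $Y$. These levels tend to $0$.
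\end{proof}

\begin{cor}\label{usc}
On a smooth stack, $\iota$ is upper semicontinuous and takes finitely many values.
\end{cor}
\begin{proof}
We may work on a chart $Z$. An algebraic model at the geometric generic point of a subvariety $T\subset Z$ spreads out over a variety dominating $T$. Saturation is expressed by finitely many fibre dimensions, so it holds over a dense open set. Thus $\iota$ is constant on a dense open subset of $T$, and is constructible. By Proposition \ref{lift} it does not decrease from the generic point of a curve to a closed point.
\end{proof}

\section{Blowing up the maximal locus}\label{res}
\summary{We show that algebraic models define a centre on the locus where the invariant is largest, and that the invariant drops after the blow-up.}

\subsection{The local picture}
Fix an algebraic model at $\xi\in Z$, and a common denominator $D$ of its weights. Multiplying them by $D$ gives weightings on $Y$ and $Y^\sharp$. Put $B=B(Y)$, and define $R$ and $B^{\un}$ as in Section \ref{blow}, relative to the open set $\pi(Y)$ of $Z$.

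\begin{lem}\label{groupoid}
After passing to an \'etale neighbourhood of $\xi$ and shrinking $Y$, the map $S\to Z$ is finite and radicial, and $R$ is smooth over $B$. Over $s=0$ and a closed point of $S$ with cone $(X,c,H,\psi)$, the groupoid $R$ is $X\times H\rightrightarrows X$, with target $\psi$. The fibre of $B^{\un}$ there is $\psi(0,H)=A\cdot0$.
\end{lem}
\begin{proof}
Work in the local ring of $Y^\sharp$ at $y_0$, with maximal ideal $\mathfrak m$ and weighting $F$. The algebra $K[z,h]$ is finite over the subalgebra generated by $z$ and $\psi$. So for large $n$,
\[F_n=J_n+F_{n+1}+\mathfrak mF_n,\qquad\text{where } J_n=\sum_i(z_i,\ z_i\circ\Phi)\,F_{n-Da_i}.\]
We have $J_{n+1}\subset J_n$, and $F_m\subset\mathfrak mF_n$ for large $m$. By Nakayama's lemma, $F_n=J_n$.

Hence, near $y_0$, the scheme $B(Y^\sharp)$ is finite over the pullback of $Q$ to $Y^\sharp$. Being normal, it is the pullback of $R$. Moreover $(z,z\circ\Phi)$ and $(z,h)$ have the same zeros, so $S\times_ZS$ coincides with the diagonal as a set near $(y_0,y_0)$. In particular $S\to Z$ is quasi-finite at $y_0$. After an \'etale base change, and after removing other parts of $S$, it is finite with $y_0$ as its only point above $\xi$. Shrinking $Z$, we may assume that the neighbourhood just considered covers $S\times_ZS$. The fibre of $R$ at $s=0$ lies above this set, and the assertions about $R$ follow. Finally $A=\theta(N)$ by saturation, so $A\cdot0=\psi(0,H)$.
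\end{proof}

Put $I_B=s^{-D}I\cO_B$. This is an ideal, since $f$ has weight $\ge1$.

\begin{lem}\label{drop}
If $b\notin B^{\un}$ is a closed point of $B$ with $s=0$, then $\iota(I_B,b)\prec\iota(I,\xi)$.
\end{lem}
\begin{proof}
The point $b$ lies in a fibre $X$ as above, outside $A\cdot0$, and $I_B$ restricts to $(c)$ on $X$. Multiply the coordinates transverse to $X$ by $\varpi$ and apply Proposition \ref{lift}. This gives $\iota(I_B,b)\preceq\iota(c,b)$.

Next we describe a saturated model of $c$ at $0\in X$. Its disc is the completion of $X\times H$, with the second factor in weight $0$, and its projection to $X$ is $\psi$. A point $(x,u)$ is an arrow from $x$ to $\psi(x,u)$. Let $\Phi((x,u),h)$ be the composite arrow $(x,u)\circ(x,h)^{-1}$, whose source is $\psi(x,h)$. This model has the cone $(X,c,H,\psi)$. So $\iota(c,0)=\iota(I,\xi)$.

Let $\beta\in X(V)$ be the translate of $b$ by $\varpi$ under the scaling action. Proposition \ref{lift}, applied along $\beta$, gives $\iota(c,b)\preceq\iota(c,0)$. Suppose that equality holds. Lift a truncation of the above model at a small level, and set $u=0$. We obtain a formal map $g$ over $V$, with $g(0)=\beta$ and reducing to the identity of $X$, such that $c\circ g$ has weight $\ge1$.

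For each $i$, consider the monomials in $g-\beta$ of weight $<a_i$. They form a basis of the $V$-module of series modulo those of weight $\ge a_i$, because they do so after reduction. Hence there is $a\in U(X)(V)$ such that $a^{-1}\circ g$ is filtered. This map reduces to the identity, so its inverse is filtered too. Therefore $c\circ a$ has weight $\ge1$. But $c\circ a-c$ has only terms of weight $<1$, so $c\circ a=c$. Then $\beta=a(0)$ lies in the orbit $A\cdot0$ over $\Omega$. The orbit is stable under scaling, so $b\in A\cdot0$, a contradiction.
\end{proof}

\begin{lem}\label{locus}
Near $\xi$, the locus where $\iota=\iota(I,\xi)$ is $\pi(S)$. Its codimension is $\dim X-\dim H$.
\end{lem}
\begin{proof}
Near $\xi$ the locus is closed and contains $\pi(S)$. If it is larger, it contains a point $x\in Z(V)$ reducing to $\xi$, with generic point outside $\pi(S)$. Choose a lift $y$ minimizing $\rho$, and $s$ with $|s|=\rho(y)<1$. By Lemma \ref{minlift}, the point $(y,s)$ reduces to some $b\notin B^{\un}$. The invariant at the generic point of $x$ is then at most $\iota(I_B,b)$, contradicting Lemma \ref{drop}. The codimension is as stated because $S\to Z$ is finite.
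\end{proof}

\subsection{Embedded resolution}
\begin{thm}\label{resolution}
Let $\cY$ be an integral closed substack, of codimension $r>0$, in a smooth irreducible stack $\cX$. There is a finite sequence of weighted blow-ups of $\cX$, with centres supported above the singular locus of $\cY$, after which the strict transform of $\cY$ is smooth. For each of these blow-ups, every geometric fibre is covered by a quasi-finite morphism from a closed substack of a weighted projective stack, on which $\cO(-E)$ pulls back to $\cO(1)$.
\end{thm}
\begin{proof}
Let $I$ be an ideal on $\cX$, different from $0$ and $\cO_\cX$. Let $\Sigma$ be the closed set where $\iota$ takes its largest value $\chi$. Choose finitely many affine charts $Z_\alpha\to\cX$ covering $\Sigma$, with algebraic models $Y_\alpha\to Z_\alpha$ as in Lemmas \ref{groupoid} and \ref{locus}, so that $S_\alpha$ maps onto the preimage of $\Sigma$. They are defined over finite extensions of $k$. As $k$ is perfect, we may regard them as smooth $k$-schemes; over $K$ they split into conjugate algebraic models. Add an affine chart of $\cX\smallsetminus\Sigma$ with the trivial weighting, and use one common denominator $D$.

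We claim that the disjoint union is a centre. Condition (C2) holds since $S_\alpha\to Z_\alpha$ is finite. For (C1), let primes denote base change to $Z'=Z_\alpha\times_\cX Z_\beta$. By Proposition \ref{unique} and Artin approximation, there is a filtered map $Y'_\alpha\to Y'_\beta$ over $Z'$, \'etale locally at each closed point of $S'_\alpha$. It induces a map $B'_\alpha\to B'_\beta$ preserving the vertices. The scheme $B'_\alpha\times_{B'_\beta}R'_\beta$ is smooth over $B'_\alpha$. It is finite over $B'_\alpha\times_{Z'\times\A^1}B'_\beta$, and equal to it where $s\ne0$. So it is the corresponding part of $R$, which proves the claim. It also follows that the global set $B^{\un}$ meets $B_\beta$ in the local one.

Let $\cX'$ be the blow-up, and $I'$ the ideal induced by $s^{-D}I$. By Lemma \ref{drop}, the invariant of $I'$ is everywhere smaller than $\chi$.

Let $n$ be the sum of $\dim\cX$ and the largest dimension of a stabilizer; it does not increase in passing to $\cX'$. In a chart, the points with the same image in $\cX$ as $\xi$ form a set of codimension at most $n$ at $\xi$, on which $\iota$ is constant. By Lemma \ref{locus}, $\dim X-\dim H\le n$. So, when we iterate, all the invariants lie in one well-ordered set, by Proposition \ref{wo}.

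Start with the ideal of $\cY$, whose invariant at the smooth points of $\cY$ is $rt$. Blow up as long as the largest invariant exceeds $rt$. These centres lie above the singular locus, and the process stops. At the end, near each point of its zero locus, the transformed ideal contains $r$ functions with independent differentials. The strict transform of $\cY$ is reduced of codimension $r$ and lies in their zero locus. Hence it is smooth.

For the last assertion, consider a fibre $X$ of $B$ as in Lemma \ref{groupoid}. Choose a graded closed subset $X_0\subset X$, of dimension $\dim X-\dim H$, meeting $\psi(0,H)$ only at $0$. The graded map $\psi:X_0\times H\to X$ has only the origin above the origin, so it is finite and surjective. Thus every orbit meets $X_0$ in a nonempty finite set, and $[(X_0\smallsetminus0)/\Gm]$ is the required cover.
\end{proof}

\section{The main theorem}\label{mainsec}
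\summary{The theorem is stated in \ref{ssstat}. We construct a smooth cobordism in \ref{sscob}, describe its quotients in \ref{ssquot}, and cross the walls in \ref{ssend}, using the charts of \ref{sschart}.}

\subsection{Statement}\label{ssstat}
\begin{thm}\label{main}
Let $\phi:X_1\dashrightarrow X_2$ be a birational map between smooth, projective, geometrically integral varieties over a perfect field. Let $U$ be the largest open set on which $\phi$ is an isomorphism. Then $\phi$ factors as
\[X_1=\cX_0\longleftarrow\cW_1\longrightarrow\cX_1\longleftarrow\cdots\longleftarrow\cW_m\longrightarrow\cX_m=X_2,\]
where:
\begin{enumerate}
\item the $\cX_i$ and $\cW_i$ are smooth proper stacks with finite diagonal, containing $U$ as a dense open substack;
\item each arrow is the weighted blow-up of a centre whose support is disjoint from $U$;
\item the coarse space of each $\cX_i$ is projective.
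\end{enumerate}
\end{thm}

\subsection{Construction of a smooth cobordism}\label{sscob}
We begin with W\l odarczyk's gluing of two line bundles \cite{W00}. Choose a very ample line bundle $L_i$ on $X_i$. Extend $L_2\otimes L_1^{-1}$ from $U$ to a line bundle $M_1$ on $X_1$, and extend its inverse to a line bundle $M_2$ on $X_2$. Twisting $M_2$ by the divisorial part of $X_2\smallsetminus U$, we may assume that every section of $L_1$ extends to a section of $L_2\otimes M_2$ vanishing on that part.

These sections then vanish on all of $X_2\smallsetminus U$. Otherwise $\phi^{-1}$ would be a morphism near some point outside $U$, and \'etale there in codimension one. By smoothness it would be \'etale, hence an open immersion, contradicting the maximality of $U$. We arrange the same for $M_1$.

Glue $T_1=\Spec_{X_1}\operatorname{Sym}M_1$ and $T_2=\Spec_{X_2}\operatorname{Sym}M_2$ along their common $\Gm$-torsor $T_U$ over $U$. We get a smooth $\Gm$-scheme $T$. Points of $T_1$ tend to the zero section $X_1$ as $\lambda\to0$ in $\Gm$, and points of $T_2$ tend to $X_2$ as $\lambda\to\infty$.

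The pullbacks of $L_1$ and $L_2$ glue to a line bundle on $T$. Each section of $L_1$ gives a section of it which vanishes outside $T_1$, and whose nonvanishing locus is affine. The same holds for $L_2$ and $T_2$, and these loci cover $T$. So $T$ is quasi-projective. By \cite{Su} it has an equivariant immersion into some $\PP^N$, of positive codimension; let $\overline T$ be its closure.

Apply Theorem \ref{resolution} to $[\overline T/\Gm]\subset[\PP^N/\Gm]$. The strict transform has the form $\cY=[\cB/\Gm]$. Here $\cB$ is an irreducible smooth proper stack with finite diagonal, which contains $T$ as an invariant open substack.

\begin{lem}
The coarse space $\overline B$ of $\cB$ embeds equivariantly in a projective space.
\end{lem}
\begin{proof}
The successive ambient stacks above $\PP^N$ are proper with finite diagonal, so they have proper coarse spaces \cite{KM}. \'Etale locally on its coarse space, such a stack has a finite flat cover by an affine scheme. Taking the norm of a local generator shows that a power of any line bundle descends to the coarse space. By the last assertion of Theorem \ref{resolution}, the bundle obtained from $\cO(-E)$ is ample on each fibre of the map of coarse spaces, hence relatively ample. By induction all these coarse spaces are projective. So is $\overline B$, being finite over the last one. It is normal and inherits the action of $\Gm$, so \cite{Su} applies.
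\end{proof}

\subsection{The quotients}\label{ssquot}
For a point $x$ of $\cB$, let $\mu_0(x)$ and $\mu_\infty(x)$ be the least and the greatest weight of a nonzero homogeneous coordinate of its image in $\overline B$. They are the weights of the limits of $x$ at $0$ and at $\infty$, and they agree exactly when $x$ is fixed. Call their values \emph{walls}. For real $a$, let
\[\cB_a=\{\mu_0\le a\le\mu_\infty\},\qquad\cY_a=[\cB_a/\Gm].\]
If $a$ is not a wall, then $[\overline B_a/\Gm]$ is proper with finite diagonal and has a projective coarse space, by geometric invariant theory \cite{Th}. So the same is true of the smooth stack $\cY_a$.

The open set where $\mu_0$ is least is irreducible, so its limits at $0$ lie in a single component of the fixed locus. This component is $X_1$, and a point whose limit is in $X_1$ belongs to $T_1$. Hence $\cY_a=X_1$ just above the first wall. Likewise $\cY_a=X_2$ just below the last one. On $T_U$, the functions $\mu_0$ and $\mu_\infty$ take these two extreme values.

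Now fix an intermediate wall $a$. Let $\cY^+=\{\mu_0=a\}$ and $\cY^-=\{\mu_\infty=a\}$. These are closed in $\cY_a$ and disjoint from $U$. Their intersection $\mathcal F$ is the set of fixed points, and for small $\varepsilon>0$,
\[\cY_{a-\varepsilon}=\cY_a\smallsetminus\cY^+,\qquad\cY_{a+\varepsilon}=\cY_a\smallsetminus\cY^-.\]
To prove Theorem \ref{main}, it remains to find centres on these two stacks, supported on $\cY^-$ and $\cY^+$ respectively, which have the same blow-up.

\subsection{Equivariant charts}\label{sschart}
Let $W$ be a smooth affine $\Gm$-scheme. Write $W^0$ for the fixed locus, and $W^+$, $W^-$ for the loci of points having a limit at $0$, at $\infty$. Let $F_n$ be the ideal generated by the homogeneous functions of weight $\le-n$.

\begin{lem}[cf.\ \cite{Dr}]\label{interp}
The ideals $F_n$ form a weighting with support $W^+$. Its degeneration $\widetilde W$ is the closure of $\{(w,s\cdot w,s):s\in\Gm\}$ in $W\times W\times\A^1$. The fibre at $s=0$ is $W^+\times_{W^0}W^-$, and the vertex is the locus where the second coordinate lies in $W^+$. A smooth equivariant morphism $W'\to W$ induces a smooth morphism $\widetilde W'\to\widetilde W$.
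\end{lem}
\begin{proof}
For a representation, with coordinates $(x_+,x_0,x_-)$ sorted by the sign of the weight, $\widetilde W$ consists of the triples
\[\bigl((x_+,x_0,s^{-1}\cdot x_-),\ (s\cdot x_+,x_0,x_-),\ s\bigr),\]
and everything is immediate. In general, choose homogeneous \'etale coordinates at a fixed point, compatibly on $W'$ and $W$. By Luna's fundamental lemma \cite{BaR}, a saturated neighbourhood of the point is obtained from a representation by \'etale base change on the quotient. Such neighbourhoods cover $W^+$ and $W^-$.
\end{proof}

We use the following case of \cite[Theorems 1.4 and 1.6]{AHHR}, combined with the rigidity of tori. Let $x$ be a closed point of a stack over $K$, with stabilizer $G_x$, and let $W_0$ be an affine $\Gm$-scheme. Then a smooth morphism $[W_0/\Gm]\to BG_x$ extends, near a given fixed point, to a smooth morphism from some $[W/\Gm]$ to the stack, with $W$ affine.

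Let $x$ be a $K$-point of $\mathcal F$. Its stabilizer $G_x$ in $\cY$ maps onto $\Gm$ with a finite kernel of bounded order. So the reduced identity component of $G_x$ is a torus. There is thus a cocharacter $\Gm\to G_x$ lifting $\lambda\mapsto\lambda^d$, with $d>0$ independent of $x$. Embed $G_x$ in $\mathrm{GL}_n$, and let $W_0$ be an invariant affine neighbourhood of the base point of $\mathrm{GL}_n/G_x$. Then $[W_0/\Gm]\to BG_x$ is smooth.

We obtain a smooth morphism $[W/\Gm]\to\cY_a$, with a fixed point above $x$. After shrinking $W$, the torsor $\cB\to\cY$ is trivialized on $W$ by a semi-invariant section. So $W\to\cY_a$ lifts to a map $W\to\cB_a$ which is equivariant for $\lambda\mapsto\lambda^d$. As before, we regard $W$ as a $k$-scheme. Call a finite disjoint union of affine $\Gm$-schemes with these two maps an \emph{equivariant chart}. It sends $W^\pm$ into $\cY^\pm$.

\begin{lem}\label{wall}
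Let $W$ be an equivariant chart, with the above weighting, viewed as a presentation of its image in $\cY_a$.
\begin{enumerate}
\item Condition \textup{(C1)} holds.
\item A point $(w_1,w_2,0)\in\widetilde W$ lies in $\widetilde W^{\un}$ if and only if $w_2$ maps into $\cY^+$.
\item If $O$ is a test ring, an $O$-point of $\cY^+$ whose closed point lies in the image of $W^0$ lifts to $W^+$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\Gamma=W\times_\cY W$, with the diagonal action of $\Gm$. Since $\cB$ has finite diagonal, $\Gamma$ is finite over $W\times W\times\Gm$, equivariantly for the trivial action on the last factor. A function of weight $-n$ on $\Gamma$ therefore satisfies a monic equation over this product, whose $j$-th coefficient has weight $-jn$. Hence $\widetilde\Gamma$ is finite over $(\widetilde W\times_{\A^1}\widetilde W)\times\Gm$, and so over $Q$. It is normal and agrees with $Q$ where $s\ne0$. Thus $R=\widetilde\Gamma$, which is smooth over $\widetilde W$ by Lemma \ref{interp}.

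(2) Arrows preserve the image of $w_2$ in $\cY$, which gives one implication. Conversely, let $w_2$ map into $\cY^+$, and let $w_0$ be the common limit of $w_1$ and $w_2$. The image of $w_2$ lies in $\cY^+\cap\cY^-$, so it is fixed, and equals the image of $w_0$. Choose an arrow $g:w_2\to w_0$ in $\Gamma$. By the finiteness in (1), $g$ has a limit $g_0:w_0\to w_0$ at $\infty$. Replacing $g$ by $g_0^{-1}g$, we may assume that $g_0$ is the identity. Then $(\mathrm{id}_{w_1},g)\in\Gamma^+\times_{\Gamma^0}\Gamma^-$ is an arrow from $(w_1,w_2,0)$ to the point $(w_1,w_0,0)$ of the vertex.

(3) Some lift has $\rho<1$. If no lift lies in $W^+$, choose by Lemma \ref{minlift} a lift $w$ minimizing $\rho$, and $s$ with $|s|=\rho(w)$. The $O$-point $s\cdot w$ maps into the closed set $\cY^+$, since its generic point does. By (2), the point $(w,s\cdot w,s)$ reduces into $\widetilde W^{\un}$. This contradicts the minimality.
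\end{proof}

\subsection{End of the proof}\label{ssend}
Apply Lemma \ref{wall} (3) to an $O$-point of $\mathcal F$, and take the limit at $0$ of the lift. This shows that the image of $W^0$ in $\mathcal F$ is stable under generization. Being constructible, it is open. So we can choose $W$ such that $W^0$ maps onto $\mathcal F$. We add a component $W'\times\Gm$, with $W'$ an affine chart of the preimage in $\cB$ of $\cY_a\smallsetminus(\cY^+\cup\cY^-)$. Then $W\to\cY_a$ is surjective.

Any $O$-point of $\cY^+$ lifts to $\cB$. Its translate by a nonzero element of the maximal ideal extends to an $O$-point with closed point in $\mathcal F$. By Lemma \ref{wall} (3) this translate lifts to some $w\in W^+(O)$. In particular $W^+$ maps onto $\cY^+$. To lift the original $O$-point as well, we use the following argument. Let $\lambda_0$ be the element by which we translated. Choose $\lambda$ with $|\lambda_0|\le|\lambda|\le1$, of least absolute value such that $w'=\lambda^{-1}\cdot w$ is an $O$-point, letting $w$ vary over the lifts to $W^+$. The minimum exists by Lemma \ref{minlift} (2), whose proof applies to the closed subspace of these lifts and to the weighting of the inverse action.

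Suppose $|\lambda|>|\lambda_0|$. Then $w'$ reduces to a point $w'_1\in W^+$ above $\mathcal F$. As in the proof of Lemma \ref{wall} (2), there is an arrow in $\Gamma^+$ from $w'_1$ to its limit. Since $\Gamma^+\to W^+$ is smooth, this arrow lifts to $O$. Its target lies in $W^+(O)$ and reduces into $W^0$, so it can be translated further, contradicting the choice of $\lambda$. Hence we may take $\lambda=\lambda_0$. Here we translate in $\cB$ by $\lambda_0^d$, so that translations in $W$ and in $\cB$ match. Then $w'$ lifts the original point, and (C2) holds.

So the weighting on $W$ is a centre on $\cY_a$ with support $\cY^+$. By Lemma \ref{wall} (2), and because $W^+$ maps onto $\cY^+$, the set $\widetilde W^{\un}$ consists of all triples $(w_1,w_2,s)$ with $w_2$ above $\cY^+$. Restrict this centre to $\cY_{a+\varepsilon}$, and let $\cW^+$ be the blow-up. It has the smooth presentation
\[\widetilde W^\circ=\{(w_1,w_2,s)\in\widetilde W:\ w_1\text{ is not above }\cY^-,\ w_2\text{ is not above }\cY^+\}.\]
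The inverse action gives in the same way a centre supported on $\cY^-$, and a blow-up $\cW^-$ of $\cY_{a-\varepsilon}$. Its degeneration is $\widetilde W$ with the two factors exchanged. So $\cW^-$ has the same presentation $\widetilde W^\circ$.

By Proposition \ref{proper}, both stacks are smooth and proper with finite diagonal. Both contain $\cY_a\smallsetminus(\cY^+\cup\cY^-)$ as a dense open substack, with preimage $\{s\ne0\}$ in $\widetilde W^\circ$. On this preimage the two maps are isomorphic, as $w_2=s\cdot w_1$. The groupoid presenting $\cW^\pm$ is normal and finite over $\widetilde W^\circ\times\widetilde W^\circ$. It is therefore the normalization of this product in the part of the groupoid where $s\ne0$. The two groupoids coincide, and $\cW^+\cong\cW^-$.

Taking for $\cX_i$ the stacks $\cY_a$ between consecutive walls, and for $\cW_i$ these common blow-ups, we obtain Theorem \ref{main}.\qed

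\begin{thebibliography}{AKMW}
\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W\l odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.
\bibitem[AQS]{AQS} D. Abramovich, M. H. Quek, B. Schober, \emph{Torus actions, weighted blow-ups, and desingularization of plane curves}, arXiv:2507.01232.
\bibitem[AT]{AT} D. Abramovich, M. Temkin, \emph{Functorial factorization of birational maps for qe schemes in characteristic 0}, Algebra Number Theory 13 (2019).
\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W\l odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).
\bibitem[AHHR]{AHHR} J. Alper, J. Hall, D. Halpern-Leistner, D. Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, arXiv:2205.08623.
\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
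\bibitem[BaR]{BaR} P. Bardsley, R. W. Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. 51 (1985).
\bibitem[BR]{BR} D. Bergh, D. Rydh, \emph{Functorial destackification and weak factorization of orbifolds}, arXiv:1905.00872.
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[CP]{CP} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[Dr]{Dr} V. Drinfeld, \emph{On algebraic spaces with an action of $\Gm$}, arXiv:1308.2604.
\bibitem[Gi]{Gi} J. Giraud, \emph{Contact maximal en caract\'eristique positive}, Ann. Sci. \'Ec. Norm. Sup\'er. 8 (1975).
\bibitem[Ha]{Ha} A. Harper, \emph{Factorization for stacks and boundary complexes}, arXiv:1706.07999.
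\bibitem[Hi]{Hi} H. Hironaka, \emph{Additive groups associated with points of a projective space}, Ann. of Math. 92 (1970).
\bibitem[KM]{KM} S. Keel, S. Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).
\bibitem[LM]{LM} Y. Loizides, E. Meinrenken, \emph{Differential geometry of weightings}, Adv. Math. 424 (2023).
\bibitem[McQ]{McQ} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).
\bibitem[PS]{PS} A. Perry, S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem[Pu]{Pu} M. Putcha, \emph{Linear algebraic monoids}, Cambridge Univ. Press, 1988.
\bibitem[QR]{QR} M. H. Quek, D. Rydh, \emph{Weighted blow-ups}, preprint, 2022.
\bibitem[St]{St} \emph{The Stacks project}, stacks.math.columbia.edu.
\bibitem[Su]{Su} H. Sumihiro, \emph{Equivariant completion}, I, II, J. Math. Kyoto Univ. 14 (1974), 15 (1975).
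\bibitem[Th]{Th} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
\bibitem[W00]{W00} J. W\l odarczyk, \emph{Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. 9 (2000).
\bibitem[W03]{W03} J. W\l odarczyk, \emph{Toroidal varieties and the weak factorization theorem}, Invent. Math. 154 (2003).
\bibitem[W22]{W22} J. W\l odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.
\end{thebibliography}
\end{document}
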